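\documentclass{article}
\usepackage[margin=1in]{geometry}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\DeclareMathOperator{\RM}{RM}
\DeclareMathOperator{\capa}{cap}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\supp}{supp}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\eps}{\varepsilon}

\title{Reed--Muller Entropies Are Ordered by Degree\\
on Almost Every Binary Symmetric Channel}
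\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Abbe and Ye conjectured that the conditional entropies arising in successive
decoding of Reed--Muller codes increase with the degree of the monomial, so that
the ``twin'' code selected by polarization is the Reed--Muller code itself. We
prove this for the binary symmetric channel at all sufficiently large lengths,
for every crossover probability outside a set of Hausdorff dimension zero. For
the remaining crossover probabilities we prove it for all but at most one pair
of adjacent degrees. The restriction on the length is necessary: for every
small crossover probability there is a length at which the conjecture is false.
The proof finds the exponential order of the entropies on both sides of
capacity. Its main step shows that a Reed--Muller code of length $n$ passes
from being decodable to having a uniform syndrome within a window of width
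$O(2^{-(\log n)^{1/6}})$.
\end{abstract}

\section{Introduction}

Reed--Muller (RM) codes and polar codes are spanned by rows of the same matrix.
A polar code keeps the rows that the channel makes reliable, while an RM code
keeps the rows of low degree. Abbe and Ye~\cite{AY19} proved that reliabilities
also polarize when the rows are decoded in order of decreasing degree. The
reliable rows span a capacity-achieving code, which they named the twin of the
RM code, and they conjectured that the two codes coincide
(see~\cite[Conjecture~1]{ASY21}).

To state the conjecture, let $n:=2^m$ and let $M$ be the $n\times n$ matrix over
$\FF_2$ with entries $M_{A,z}:=\prod_{i\in A}z_i$, where $A\subseteq[m]$ and
$z\in\FF_2^m$. The rows with $|A|\le r$ span the code $\RM(m,r)$. Let $U$ be a
uniform row vector and let $Y$ be the result of sending $UM$ through the binary
symmetric channel (BSC) with crossover probability $p$. Order the sets so that
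larger sets come first, and put $H_A:=H(U_A\mid Y,(U_B)_{B<A})$. The conjecture
is that
\begin{align}\label{eq:conj}
 |A|>|B|\implies H_A\ge H_B\;.
\end{align}
Abbe, H\k{a}z{\l}a and Nachum~\cite{AHN21} took \eqref{eq:conj} as their goal.
They proved it for most pairs with $|A|,|B|=m/2+O(\sqrt m)$ whose sizes differ
by a large multiple of $\sqrt m$, and showed that the inequalities they used
cannot give the full statement. RM codes have since been shown to achieve
capacity by other methods~\cite{RP24,AS23}, but these leave \eqref{eq:conj}
open. We prove the following.

\begin{theorem}[Cf.~Theorem~\ref{thm:main}]\label{thm:order}
Fix $0<p<1/2$. If $m$ is large enough, then $|A|>|B|$ implies $H_A>H_B$, except
possibly when $|A|=r+1$, $|B|=r$ and the rate of $\RM(m,r)$ is within
$2^{-m^{1/6}}$ of the capacity. There is at most one such $r$. If $p$ lies
outside a certain set of Hausdorff dimension zero, then for large $m$ there is
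none.
\end{theorem}

Thus, for almost every $p$, all large $m$ and every $r$, the rows of least
entropy, taken up to the dimension of $\RM(m,r)$, span exactly $\RM(m,r)$. For
every $p$ and large $m$, a difference of two in the degrees suffices.

The conjecture was made for all lengths, and in that form it is false.

\begin{theorem}\label{thm:counter}
For every $\eps>0$ and every sufficiently small $p>0$ there are $m$ and
$A,B\subseteq[m]$ with $|A|=|B|+1$, $H_A<\eps$ and $H_B>1-\eps$.
\end{theorem}

In~\cite{AY19,AHN21} the entropies are compared through channel degradations
that are valid for every $p$. Theorem~\ref{thm:counter} shows that no argument
of this kind can prove \eqref{eq:conj}. We instead estimate the entropies.
Below capacity, $H_B$ turns out to have the exponential order that it has in a
repetition code of length $2^{m-|B|}$. Above capacity, $1-H_A$ has the
exponential order that it has for one parity of $2^{|A|}$ noise bits.

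The difficulty is that the rates of consecutive RM codes differ by only
$\Theta(1/\sqrt m)$. Both estimates must therefore hold at a much smaller
distance from capacity. We obtain this from a new sharp threshold argument,
outlined in Section~\ref{sec:outline}.

Our result has limits. It does not decide the exceptional pair of degrees,
which occurs, for instance, for every odd $m$ when the capacity is exactly
$1/2$. We treat only the BSC, and we give no efficient decoder.

\subsection{Comparison with earlier work}

Inequality \eqref{eq:conj} was known for $m\le4$ and for
$A\supseteq B$~\cite{AY19}. It was also known when $B$ arises from $A$ by
repeatedly increasing an element or replacing two elements by
one~\cite{AHN21}.

Capacity was established for the erasure channel (BEC) in~\cite{KKM17}, and for
general symmetric channels in~\cite{RP24} for bit error and in~\cite{AS23} for
block error. Further proofs appear in~\cite{ASSV24,Pfi26}. The best gap to
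capacity that we know of in the literature for the BSC is
$O(\log m/\sqrt m)$, which follows from Pfister's bound~\cite{Pfi26}. It leaves
on the order of $\log m$ degrees below capacity undecided. For degrees above
capacity it controls only the sum of the numbers $1-H_A$, with a precision far
too weak for \eqref{eq:conj}. The block error transition is known to have width
$n^{-1/2+o(1)}$~\cite{HKO18}, but it has been located with that precision only
on the BEC~\cite{BEC26} (see~\cite[Section~1.2]{Pfi26}). Uniformity of the
syndrome of RM codes is studied in~\cite{PB23}.

We borrow several ideas. Restriction to subspaces of small codimension comes
from~\cite{RP24,AS23}. Lemma~\ref{lem:side} is a variant of the pinning
lemma~\cite{Mon08,RT12}. The coupling in Lemma~\ref{lem:subspace} is modeled on
Marton's~\cite{Mar86}. Following a conditional covariance matrix as information
is revealed is in the spirit of stochastic localization~\cite{Eld20}. The last
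step of the proof combines the weight bound of Kaufman, Lovett and
Porat~\cite{KLP12} with a sharp threshold for heavy codewords, as
in~\cite{TZ00,HKO18}.

\section{Background and Notation}

\subsection{Our setting}

Let $Y=UM+E$, where $E$ has i.i.d.\ Ber$(p)$ entries. As in~\cite{AY19,AHN21},
we write $A<B$ if $|A|>|B|$, or if $|A|=|B|$ and the largest element of
$A\triangle B$ lies in $B$. The rule for ties matters only in
Section~\ref{sec:counter}. Put $W:=EM^{-1}$, so that
$W_A=\sum_{z:\supp(z)\subseteq A}E_z$. Since $U=YM^{-1}+W$ and $Y$ is
independent of $E$,
\begin{align}\label{eq:W}
 H_A=H(W_A\mid W_{<A})\;.
\end{align}
The vector $(W_A)_{|A|>r}$ is the syndrome of $E$ for $\RM(m,r)$.

It is convenient to describe a BSC by its \emph{correlation}, which is one minus
twice its crossover probability. Its capacity is
$\capa(\theta):=1-h((1-\theta)/2)$, where $h$ is the binary entropy function.
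The power series of $\capa$ has only even terms, with nonnegative coefficients.
Hence
\begin{align}\label{eq:cap}
 \theta^2/2\le\capa(\theta)\;,\qquad
 \capa(\theta x)\le\capa(\theta)\,x^2\quad\text{for }|x|\le1\;.
\end{align}
For our fixed channel we set
\[
 \theta_0:=1-2p\;,\qquad C:=\capa(\theta_0)\;,\qquad \beta:=2\sqrt{p(1-p)}\;.
\]

\subsection{Miscellaneous notation}

The rate of $\RM(m,r)$ is $R(m,r)$. A \emph{flat} is an affine subspace of
$\FF_2^m$. We write $x_S$ for the restriction of a vector to $S$, and
$x_{\sim z}$ for $x$ with coordinate $z$ removed. The norm $\|\cdot\|$ is
Euclidean and $\|x\|_S:=\|x_S\|$. We identify a codeword $c$ with its support
and write $|c|$ for its weight. A nonzero word is \emph{light} if
$|c|\le n^{0.95}$ and \emph{heavy} otherwise. Entropies are in bits.

Except in Section~\ref{sec:counter}, $p$ is fixed, $m$ is large, and implied
constants depend only on $p$. We use the parameters
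\[
 k:=\lceil m^{1/5}\rceil\;,\quad \lambda:=2^{-k}\;,\quad K:=2^{k/12}\;,\quad
 \Delta:=m^{-1/4}\;,\quad \delta_0:=K^{-1/2}\;,\quad \delta:=2^{-m^{1/6}}\;.
\]
Note that $\lambda=K^{-12}$ and $\delta_0=o(\delta)$, and that $K=n^{o(1)}$
grows faster than every power of $m$.

\section{Preliminaries}

We use two known theorems on RM codes. The first is a special case
of~\cite[Theorem~1.1]{Pfi26}.

\begin{theorem}[Pfister]\label{thm:pfister}
For large $m$, on every BSC or BEC with capacity at least $R(m,r)+m^{-1/3}$,
the block error probability of $\RM(m,r)$ under optimal decoding is at most
$2^{-2m}$.
\end{theorem}

\begin{theorem}[Wei~\cite{Wei91}; see also~\cite{KS05}]\label{thm:wei}
If $T\subseteq\FF_2^m$, $\ell\le m$ and $|T|\le2^\ell$, then the restriction of
$\RM(m,r)$ to $T$ has dimension at least $R(\ell,r)|T|$.
\end{theorem}

In its usual form, Wei's theorem bounds this dimension from below by the number
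of integers in $[0,|T|)$ that have at most $r$ binary ones. These $|T|$ integers
form a down-set in $\{0,1\}^\ell$, so Harris's inequality gives the form above.

The next fact follows from the Berry--Esseen theorem and Stirling's formula.
Here $\Phi$ is the Gaussian distribution function.

\begin{fact}\label{fac:rate}
If $R(m,r)=C+o(1)$, then $r=m/2+O(\sqrt m)$, consecutive rates near $R(m,r)$
differ by $\Theta(1/\sqrt m)$, and for integers $0\le a,b\le3k$,
\[
 R(m-a,r-b)=\Phi\Big(\frac{2r-m+a-2b}{\sqrt m}\Big)+O(1/\sqrt m)\;.
\]
\end{fact}

From now on, except in Section~\ref{sec:counter}, $X$ denotes a uniform codeword
of $\cC:=\RM(m,r)$ and $Y$ denotes its image under the channel. By \eqref{eq:W}
and the chain rule,
\begin{align}\label{eq:sums}
 \sum_{|B|\le r}H_B=H(X\mid Y)\;,\qquad\sum_{|A|>r}(1-H_A)=n-H(Y)\;.
\end{align}
The last two statements of this section are proved in
Section~\ref{sec:remaining}.

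\begin{fact}\label{fac:lower}
Let $A\subseteq[m]$ and $d:=2^{m-|A|}$. Then $H_A=\Omega(\beta^{d}/\sqrt d)$ and
$1-H_A\ge\frac12\theta_0^{2\cdot2^{|A|}}$.
\end{fact}

\begin{lemma}\label{lem:weights}
Let $r\le0.51m$ and $d:=2^{m-r}$. Uniformly for $0<x\le1-\delta_0$,
\[
 \sum_{c\in\RM(m,r)\text{ light}}x^{|c|}\le e^{O(m^3)}x^{(1-o(1))d}\;.
\]
If $r\le0.3m$ and $x<1$ is fixed, the same bound holds for the sum over all
nonzero codewords.
\end{lemma}

\section{Our Result}

Our main theorem says that the bounds in Fact~\ref{fac:lower} have the correct
exponents.

\begin{theorem}\label{thm:main}
Fix $0<p<1/2$. The following hold as $m\to\infty$, uniformly in $r$ and in the
sets.
\begin{enumerate}
\item If $R(m,r)\le C-\delta$ and $|B|=r$, then
 $H_B=\beta^{(1+o(1))2^{m-|B|}}$.
\item If $R(m,r)\ge C+\delta$ and $|A|=r+1$, then
 $1-H_A=\theta_0^{(2+o(1))2^{|A|}}$.
\end{enumerate}
\end{theorem}

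The proof gives the first expression as an upper bound on the block error
probability of $\RM(m,r)$. It gives the second as an upper bound on the relative
entropy between the syndrome and the uniform distribution.

\begin{proof}[Proof of Theorem~\ref{thm:order}]
Suppose that $|A|>r\ge|B|$ and $|R(m,r)-C|\ge\delta$.

If $R(m,r)<C$, put $d:=2^{m-|B|}$, which tends to infinity. Then
$H_B\le\beta^{(1-o(1))d}$, while $H_A=\Omega(\beta^{d/2}/\sqrt d)$ by
Fact~\ref{fac:lower}. If $R(m,r)>C$, put $d:=2^{|A|}$, which again tends to
infinity. Then $1-H_A\le\theta_0^{(2-o(1))d}$, while
$1-H_B\ge\frac12\theta_0^{d}$. In both cases $H_A>H_B$.

By Fact~\ref{fac:rate}, at most one $r$ has $|R(m,r)-C|<\delta$. This proves the
first two claims. For each $m$, the capacities for which such an $r$ exists are
covered by $m+1$ intervals of length $2^{1-m^{1/6}}$. Since
$\sum_m(m+1)2^{-sm^{1/6}}<\infty$ for every $s>0$, the capacities covered for
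infinitely many $m$ form a set of Hausdorff dimension zero. The map $p\mapsto C$
is locally bi-Lipschitz on $(0,1/2)$, so the same is true of the corresponding
values of $p$.
\end{proof}

\section{Proof Outline}\label{sec:outline}

\subsection{Warm-up: what has to be excluded}

On the BSC with correlation $\theta$, the two sums in \eqref{eq:sums} satisfy
\begin{align}\label{eq:balance}
 H(X\mid Y)-\big(n-H(Y)\big)=n\big(R(m,r)-\capa(\theta)\big)\;.
\end{align}
The ordering is in danger when both sums are large. In that case the output is
visibly nonuniform, yet it does not determine the codeword. This is what happens
in Theorem~\ref{thm:counter}. We show that at constant rate it can happen only
very close to capacity.

\begin{theorem}\label{thm:threshold}
If $R(m,r)\le C-\delta$, then $H(X\mid Y)\le2n^{3/4}$ on the BSC with
correlation $\theta_0-\delta_0$. If $R(m,r)\ge C+\delta$, then
$n-H(Y)\le2\sqrt n$ on the BSC with correlation $\theta_0+\delta_0$.
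\end{theorem}

Theorem~\ref{thm:main} follows from this by concentration of measure and
Lemma~\ref{lem:weights}. Most of the work goes into Theorem~\ref{thm:threshold}.

\subsection{Proof sketch}

Fix $r$ with $R:=R(m,r)=C+O(1/\sqrt m)$, and define $\theta^*>0$ by
$\capa(\theta^*)=R$. We switch to $\pm1$ notation. Thus $Y=Xe$, a coordinatewise
product, where the noise $e$ has i.i.d.\ entries with mean $\theta$. Let
\[
 F_z(y):=\EE[X_z\mid Y_{\sim z}=y_{\sim z}]\;,\qquad f_z:=F_z(e)\;.
\]
Since $\cC$ is linear, $F_z(Y)=X_zf_z$. So $f_z$ measures how well the other
outputs predict $X_z$, and it does not depend on $e_z$. We have
\[
 q=q(\theta):=\EE f_z=\EE f_z^2\;,\qquad v=v(\theta):=\Var f_z=q(1-q)\;.
\]
The affine group preserves $\cC$ and is doubly transitive, so these numbers do
not depend on $z$. The function $q$ is smooth and nondecreasing. Let
$L:=\ln(q/(1-q))$.

\begin{definition}\label{def:regular}
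We call $\theta$ \emph{regular} if $|\theta-\theta^*|\le1/m$,
$v(\theta)\ge n^{-1/2}$, and $|L(\theta')-L(\theta)|\le K|\theta'-\theta|$
whenever $|\theta'-\theta|\le1/K$.
\end{definition}

A slow transition would contain a regular point, so our aim is:

\begin{proposition}\label{prop:none}
For large $m$ there is no regular $\theta$.
\end{proposition}

In the next three lemmas, $\theta$ is assumed to be regular. The letter $w$
stands for either of the vectors $(f_z)_z$ and $(f_z^2)_z$, so that
$|w_z|\le1$ and $\Var w_z\le4v$. The first lemma says that little of the
variance of $w$ lies in a subspace of small dimension, even if the subspace is
chosen after seeing part of the noise.

\begin{lemma}\label{lem:subspace}
Let $S\subseteq\FF_2^m$, and let $\Pi$ be an orthogonal projection on
$\mathbb R^n$ that depends on $e_S$ and has expected rank at most $d$. For
$0<\eta\le1/K$,
\[
 \EE\tr\big(\Pi\Cov(w\mid e_S)\big)=O\big(K\eta vn+md/\eta^5\big)\;.
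\]
\end{lemma}

Now fix a flat $V$ of codimension $k$, so that $|V|=\lambda n$. A random flat
samples the coordinates in a pairwise balanced way. From this and
Lemma~\ref{lem:subspace} we deduce that $w_V$ is as hard to describe as a vector
with independent entries.

\begin{lemma}\label{lem:flat}
For every discrete random variable $\Lambda$ jointly distributed with $e$,
\[
 \sum_{z\in V}\Var\EE[w_z\mid\Lambda,e_V]
 =O\Big(\sqrt{v|V|\cdot I(\Lambda;e_{V^c}\mid e_V)}+\frac mK\,v|V|\Big)\;.
\]
\end{lemma}

The structure of RM codes says the opposite. The restriction of $\cC$ to $V$ is
$\RM(m-k,r)$, and the subcode $\cC_V$ of words supported in $V$ is
$\RM(m-k,r-k)$. Both have rate $R+o(1)$. So very little information crosses
between $V$ and its complement, and we use this to give a short description of a
constant fraction of $w_V$.

When $q$ is not small, a sample from the posterior is such a description. When
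$q$ is small, we first show that the predictable coordinates have low rank.
Write $\rho(T)$ for the dimension of the restriction of $\cC_V$ to
$T\subseteq V$.

\begin{lemma}\label{lem:rank}
Let $\sigma:=K^{-2}$, $\pi_z:=f_z^2/(f_z^2+\sigma^2)$ and $\tau:=\EE\pi_z$.
Given $e$, form $T\subseteq V$ by including each $z\in V$ independently with
probability $\pi_z$. Then $q\le(1+\sigma^2)\tau$ and
\[
 \EE\rho(T)\le\big(\capa(\theta)\,q+O(K^{-3})\,\tau\big)|V|\;.
\]
\end{lemma}

A set of such low rank contains many dual codewords, and one of them gives the
short description. When $q$ is extremely small, the rank bound contradicts
Theorem~\ref{thm:wei} directly.

\section{Proof of Theorem~\ref{thm:main}}

In Sections~\ref{sec:subspace}--\ref{sec:none}, $\theta$ is regular. We first
record three simple observations. By Bayes' rule,
\[
 G_z:=\EE[X_z\mid Y]=\Psi(F_z(Y),Y_z)\;,\qquad
 \Psi(x,y):=\frac{x+\theta y}{1+\theta xy}\;.
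\]
We have $\Psi(-x,-y)=-\Psi(x,y)$, and $\partial_x\Psi(x,\pm1)=\Theta(1)$ on
$[-1,1]$. Next, since $q'=vL'$ and $|(\ln v)'|\le L'$, regularity gives
\begin{align}\label{eq:window}
 |q(\theta')-q|\le3K\eta v\quad\text{and}\quad v(\theta')\le3v
 \qquad\text{whenever }|\theta'-\theta|\le\eta\le1/K\;.
\end{align}
Finally, let $f_z^{j}$ be $f_z$ evaluated with $e_j$ flipped. We check in
Section~\ref{sec:remaining} that
\begin{align}\label{eq:influence}
 \EE(f_z-f_z^{j})^2=O(Kv/n)\;.
\end{align}

\subsection{Proof of Lemma~\ref{lem:subspace}}\label{sec:subspace}

We begin by showing that a small amount of side information about the noise
hardly changes the posterior means.

\begin{lemma}\label{lem:side}
Let $N$ be a discrete random variable such that $(e,N)$ is independent of $X$.
For $0<\eta\le1/K$,
\[
 \sum_z\EE\big(\EE[X_z\mid Y,N]-G_z\big)^2=O\big(K\eta vn+I(N;e)/\eta^2\big)\;.
\]
\end{lemma}

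\begin{proof}
Write $e$ as the product of an i.i.d.\ vector $e^+$ with mean $\theta+\eta$ and
an independent i.i.d.\ vector. Take $e^+$ independent of $(X,N)$ given $e$, and
let $Y^+:=Xe^+$. Order the coordinates and put $\cG_z:=(Y,Y^+_{<z})$. Then
\[
 \sum_zI(Y_z^+;N\mid\cG_z)=I(Y^+;N\mid Y)\le I(X;N\mid Y)\le I(e;N)\;.
\]
We have $\EE[Y_z^+\mid X,\cG_z,N]=\alpha X_z+\alpha'Y_z$ for constants
$\alpha,\alpha'$. The equations $\EE e_z^+=\theta+\eta$ and
$\EE e_z^+e_z=\theta/(\theta+\eta)$ give
\[
 \alpha=\frac{(\theta+\eta)^2-\theta^2}{(\theta+\eta)(1-\theta^2)}\ge\eta\;.
\]
By Pinsker's inequality, therefore,
\[
 \sum_z\EE\big(\EE[X_z\mid\cG_z,N]-\EE[X_z\mid\cG_z]\big)^2\le2I(e;N)/\eta^2\;.
\]
Moreover, $\EE[X_z\mid\cG_z]=\Psi(F_z',Y_z)$, where
$F'_z:=\EE[X_z\mid Y_{\sim z},Y^+_{<z}]$. By orthogonality of conditional
expectations, $\EE(F_z'-F_z(Y))^2\le q(\theta+\eta)-q$. So \eqref{eq:window}
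gives $\EE(\EE[X_z\mid\cG_z]-G_z)^2=O(K\eta v)$. Together, the two estimates
bound $\sum_z\EE(\EE[X_z\mid\cG_z,N]-G_z)^2$ as required. Taking conditional
expectations given $(Y,N)$ can only decrease this sum.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:subspace}]
Let $\Lambda$ list the coordinates of $\Pi w$ in an orthonormal basis of the
range of $\Pi$, rounded to integers. Since $\|w\|\le\sqrt n$, we have
$J:=H(\Lambda\mid e_S)\le md$. Given $e_S$ and $\Lambda$, the vector $\Pi w$ is
known up to mean squared error $d$. It therefore suffices to prove
\begin{align}\label{eq:decouple}
 \EE\big\|\EE[w\mid e_S,\Lambda]-\EE[w\mid e_S]\big\|^2=O(\mathcal E)\;,\qquad
 \mathcal E:=K\eta vn+J/\eta^5\;.
\end{align}
We add noise to $e$ in a way that removes its dependence on $\Lambda$, and then
show that $f$ barely changes.

\emph{The coupling.} Order the coordinates with $S$ first. Put $u_j:=0$ for
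$j\in S$, and $u_j:=\EE[e_j\mid\Lambda,e_{<j}]-\theta$ for $j\notin S$. Then
$\EE u_j=0$, and $\sum_j\EE u_j^2\le2J$ by the chain rule and Pinsker's
inequality. Let $t:=1-\eta$. Given $(e,\Lambda)$, draw independent signs
$\hat e_j$ with means
\[
 t(e_j-u_j)\quad\text{if }|u_j|\le\eta/2\;,\qquad\qquad
 t\theta\quad\text{otherwise.}
\]
For $j\notin S$, the mean of $\hat e_j$ given $(\Lambda,e_{<j},\hat e_{<j})$ is
exactly $t\theta$. For $j\in S$, the sign $\hat e_j$ is an ordinary noisy copy
of $e_j$. Hence $\hat e$ is i.i.d.\ with mean $t\theta$, and it is independent
of $\Lambda$ given $e_S$.

Let $N:=e\hat e$. Given $(e,\Lambda)$, compare the law of $N_j$ with the law of
a sign with mean $t$. Their $\chi^2$-divergence is at most $u_j^2/\eta$ in the
first case above, and at most $4/\eta\le16u_j^2/\eta^3$ in the second. So
$I(N;e)=O(J/\eta^3)$, and Lemma~\ref{lem:side} gives
\begin{align}\label{eq:sideused}
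 \sum_z\EE\big(\EE[X_z\mid Y,N]-G_z\big)^2=O(\mathcal E)\;.
\end{align}

\emph{An almost optimal estimator.} Let $\hat F_z$ be the function $F_z$ for
correlation $t\theta$, and put
\[
 \hat f_z:=\hat F_z(\hat e)\;,\qquad
 \hat G_z:=\Psi(\hat F_z(YN),Y_z)=X_z\Psi(\hat f_z,e_z)\;.
\]
For $y=\pm1$, write $(1-\Psi(x,y))^2=\ell_0(x)+(y-\theta)\ell_1(x)$, where
$\ell_1$ is $O(1)$-Lipschitz. Then
\[
 \EE(X_z-\hat G_z)^2=\EE\ell_0(\hat f_z)+\EE\big[(e_z-\theta)\ell_1(\hat f_z)\big]\;.
\]

The first term is the value that the left side would have if $N$ were i.i.d.\
with mean $t$ and independent of $(X,e)$. In that experiment $G_z$ is the best
estimator given $(Y,N)$, and
$\EE(\hat F_z(YN)-F_z(Y))^2=q-q(t\theta)$. So the first term exceeds
$\EE(X_z-G_z)^2$ by $O(q-q(t\theta))=O(K\eta v)$.

The second term equals $\EE[u_z\ell_1(\hat f_z)]$. Indeed, if $z\in S$, then
$\hat e_{\sim z}$ is independent of $e_z$. If $z\notin S$, then $\hat e_{>z}$ is
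independent of $(\Lambda,e_{\le z},\hat e_{\le z})$, and
$\EE[e_z-\theta\mid\Lambda,e_{<z},\hat e_{<z}]=u_z$. Since $\EE u_z=0$ and
$\Var\hat f_z\le3v$, the second term is $O(\sqrt{v\,\EE u_z^2})$. Summing over
$z$,
\begin{align}\label{eq:regret}
 \sum_z\Big(\EE(X_z-\hat G_z)^2-\EE(X_z-G_z)^2\Big)
 \le O\big(K\eta vn+\sqrt{vnJ}\big)=O(\mathcal E)\;.
\end{align}

\emph{Conclusion.} Let $\mathcal A:=\sum_z\EE(\hat G_z-G_z)^2$. We have
\[
 (\hat G_z-G_z)^2=(X_z-\hat G_z)^2-(X_z-G_z)^2+2(X_z-G_z)(\hat G_z-G_z)\;.
\]
Both $G_z$ and $\hat G_z$ are functions of $(Y,N)$. So, inside the expectation
of the last term, we may replace $X_z$ by $\EE[X_z\mid Y,N]$. Then
\eqref{eq:sideused} and \eqref{eq:regret} give
$\mathcal A=O(\mathcal E+\sqrt{\mathcal E\mathcal A})$, that is,
$\mathcal A=O(\mathcal E)$. As $\partial_x\Psi=\Theta(1)$, it follows that
$\EE\|w-\hat w\|^2=O(\mathcal E)$, where $\hat w$ is defined from $\hat f$ as
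$w$ is from $f$. Finally, $\EE[\hat w\mid e_S,\Lambda]=\EE[\hat w\mid e_S]$, so
the left side of \eqref{eq:decouple} is at most $\EE\|w-\hat w\|^2$.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:flat}}

By affine symmetry, we may move $V$ and $\Lambda$ by a uniformly random affine
permutation. Then $V$ is independent of $e$. It contains a given point with
probability $\lambda$, and two given points with a probability
$\lambda'\le\lambda^2$ that does not depend on the points. Choose also a
uniformly random ordering $j_1,\ldots,j_n$ of the coordinates. Conditional
expectations are taken with these two choices fixed, while a plain $\EE$ also
averages over them.

Let $\cF_i$ be generated by $e_{j_1},\ldots,e_{j_{i-1}}$, and let $\cG_i$ be
generated by $\cF_i$, $\Lambda$ and $e_V$. Put
\[
 \xi_i:=\frac{e_{j_i}-\theta}{\sqrt{1-\theta^2}}\;,\qquad
 D_i:=\EE[\xi_iw\mid\cF_i]\;,\qquad
 D_i':=\EE[w\mid\cG_{i+1}]-\EE[w\mid\cG_i]\;.
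\]
The martingale $\EE[w\mid\cF_i]$ has increments $\xi_iD_i$. Hence
$\sum_i\EE\|D_i\|^2\le4vn$, and the quantity we must bound equals
\begin{align}\label{eq:explained}
 \sum_i\EE\big(\|D_i\|_V^2-\|D_i'\|_V^2\big)\;.
\end{align}

Let $\Gamma_i:=\Cov(w\mid\cF_i)$, and let $\Pi_i$ project onto its eigenvectors
with eigenvalue above $1/\lambda$. Let $a_i$ agree with $D_i-\Pi_iD_i$ on $V$
and vanish elsewhere. Put $u_i:=\EE[\xi_i\mid\cG_i]$. Since $\xi_i$ is
$\cG_{i+1}$-measurable,
\begin{align*}
 \langle a_i,D_i\rangle
 &=\EE\big[\xi_i\langle a_i,D_i'\rangle\mid\cF_i\big]
 +\EE\big[u_i\big\langle a_i,\EE[w\mid\cG_i]-\EE[w\mid\cF_i]\big\rangle\mid\cF_i\big]\\
 &\le\tfrac12\|a_i\|^2+\tfrac12\EE\big[\|D_i'\|_V^2\mid\cF_i\big]
 +\sqrt{\EE[u_i^2\mid\cF_i]\cdot a_i^T\Gamma_ia_i}\;.
\end{align*}
Also $2\langle a_i,D_i\rangle-\|a_i\|^2=\|D_i\|_V^2-\|\Pi_iD_i\|_V^2$. We use
these two relations when $j_i\notin V$, and discard $\|D_i'\|_V^2$ otherwise.
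This bounds \eqref{eq:explained} by
$\Sigma_1+\Sigma_2+2\sqrt{\Sigma_3\Sigma_4}$, where
\begin{align*}
 \Sigma_1&:=\sum_i\EE\big[\|D_i\|_V^2\,1_{j_i\in V}\big]\;,&
 \Sigma_2&:=\sum_i\EE\|\Pi_iD_i\|_V^2\;,\\
 \Sigma_3&:=\sum_i\EE\big[u_i^2\,1_{j_i\notin V}\big]\;,&
 \Sigma_4&:=\sum_i\EE\big[a_i^T\Gamma_ia_i\big]\;.
\end{align*}
We estimate the four sums, using that $D_i$, $\Gamma_i$ and $\Pi_i$ are
independent of $V$.

Entry $j_i$ of $D_i$ is zero, because $w_z$ does not depend on $e_z$. So
$\Sigma_1\le4\lambda^2vn=4\lambda v|V|$.

The expected rank of $\Pi_i$ is at most $\lambda\,\EE\tr\Gamma_i\le4\lambda vn$.
Lemma~\ref{lem:subspace} with $\eta=K^{-2}$ gives
\[
 \EE\tr(\Pi_i\Gamma_i)=O\big(vn/K+m\lambda K^{10}vn\big)=O(vn/K)\;.
\]
Given $j_1,\ldots,j_{i-1}$, the coordinate $j_i$ is uniform among $n-i+1$
possibilities, and their normalized noise variables are orthonormal. By Bessel's
inequality, $\EE\|\Pi_iD_i\|^2\le\EE\tr(\Pi_i\Gamma_i)/(n-i+1)$. Summing over
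$i$ gives $\Sigma_2=O(mv|V|/K)$.

Pinsker's inequality and the chain rule give
$\Sigma_3=O(I(\Lambda;e_{V^c}\mid e_V))$.

Finally, let $x:=D_i-\Pi_iD_i$. The average of $a_i^T\Gamma_ia_i$ over $V$ is
\[
 (\lambda-\lambda')\sum_zx_z^2(\Gamma_i)_{zz}+\lambda'x^T\Gamma_ix
 \le2\lambda\|x\|^2\le2\lambda\|D_i\|^2\;.
\]
So $\Sigma_4\le8v|V|$, and the lemma follows.\qed

\subsection{Proof of Lemma~\ref{lem:rank}}

The bound on $q$ holds because $\pi_z\ge f_z^2/(1+\sigma^2)$. For $z\in V$, let
$o_z:=\sign f_z$ if $z\in T$ and $o_z:=0$ otherwise. Put $O:=X_Vo$. Since
$X_zf_z=F_z(Y)$, the vector $O$ can be sampled from $Y$ alone. We estimate
$I(X;O\mid Y_{V^c})$ in two ways.

\emph{Upper bound.} By data processing, the chain rule and $H(Y_z)=1$,
\[
 I(X;O\mid Y_{V^c})\le I(Y_V;O\mid Y_{V^c})
 \le\sum_{z\in V}\Big(I(Y_z;Y_{\sim z})+I(Y_z;O\mid Y_{\sim z})\Big)\;.
\]
By \eqref{eq:cap},
\begin{align}\label{eq:extr}
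 I(Y_z;Y_{\sim z})=\EE\capa(\theta f_z)\le\capa(\theta)\,q\;.
\end{align}
For the other term, suppose that a bit selects one of two laws $P_0,P_1$.
Bounding relative entropy by $\chi^2$-divergence shows that a sample carries
$O(\sum_x(\sqrt{P_0(x)}-\sqrt{P_1(x)})^2)$ information about the bit. This
squared Hellinger distance is subadditive over independent coordinates. Given
$Y$, the square roots of the three probabilities of $O_{z'}$ form the vector
\[
 \frac{(\sigma,\ \max(F,0),\ \max(-F,0))}{\sqrt{\sigma^2+F^2}}\;,\qquad
 F:=F_{z'}(Y)\;,
\]
which is $O(1/\sigma)$-Lipschitz in $F$. By \eqref{eq:influence},
\[
 I(Y_z;O\mid Y_{\sim z})=O(\sigma^{-2})\sum_{z'\in V}\EE(f_{z'}-f_{z'}^z)^2
 =O(\sigma^{-2}\lambda Kv)=O(K^{-7}q)\;.
\]

\emph{Lower bound.} Let $\mathcal K:=(X_{V^c},Y_{V^c})$. Since $X_{V^c}$ is a
function of $X$, and $(e,o)$ is independent of $X$,
\[
 I(X;O\mid Y_{V^c})\ge I(X;O\mid\mathcal K)
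 =H(O\mid\mathcal K,T)-H(o\mid e_{V^c},T)\;.
\]
Given $X_{V^c}$, the word $X_V$ is uniform in a coset of $\cC_V$. Hence
$H(O\mid\mathcal K,T)\ge H(O\mid\mathcal K,o)=\EE\rho(T)$.

To bound the remaining entropy, guess $o_z$ by the sign of
$\bar f_z:=\EE[f_z\mid e_{V^c}]$. If the guess is wrong, then
$f_z^2\le(f_z-\bar f_z)^2$. By the Efron--Stein inequality and
\eqref{eq:influence}, the probability that $z\in T$ and the guess is wrong is
\[
 \eps_z\le\sigma^{-2}\,\EE(f_z-\bar f_z)^2=O(\sigma^{-2}\lambda Kv)=O(K^{-7}\tau)\;.
\]
Using $h(x)\le2\sqrt x$, we get
$H(o\mid e_{V^c},T)\le\sum_{z\in V}\tau h(\eps_z/\tau)=O(K^{-3}\tau|V|)$.
Comparing the two bounds proves the lemma.\qed

\subsection{Proof of Proposition~\ref{prop:none}}\label{sec:none}

Suppose that $\theta$ is regular. Then $\capa(\theta)=R+O(1/m)$ and
$v|V|\ge n^{1/2-o(1)}$. By Fact~\ref{fac:rate}, the rates of $\RM(m-k,r)$ and of
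$\cC_V$ are both $R+O(k/\sqrt m)=R+o(\Delta)$. We reach a contradiction in each
of three cases.

\paragraph{Case 1: $q\ge1/8$.}
Draw $X'$ from the posterior given $Y$, and put $c:=XX'$ and $e':=ec=X'Y$. The
vector $e'$ has the same law as $e$, and $\EE[c_z\mid e]=\Psi(f_z,e_z)$. Since
$\partial_x\Psi=\Theta(1)$ and $e_z$ is independent of $f_z$, we have
$\Cov(c_z,f_z)=\Omega(v)$. Also $\EE c_z=\EE G_z^2\ge q$, so both
$\Pr[c_z=-1]$ and $\Var c_z$ are $O(1-q)=O(v)$. Therefore
\begin{align}\label{eq:case1}
 \sum_{z\in V}\Var\EE[f_z\mid c_V,e_V]
 \ge\sum_{z\in V}\frac{\Cov(c_z,f_z)^2}{\Var c_z}=\Omega(v|V|)\;.
\end{align}

On the other hand, $c_V$ has a short description. Write $e'=e''N$, where $e''$
is i.i.d.\ with mean $\theta+\Delta$ and $N$ is an independent i.i.d.\ vector.
Take $N$ independent of $e$ given $e'$. The vector $e_VN_V$ equals $e''_Vc_V$,
and $c_V\in\RM(m-k,r)$. So it determines the syndrome of $e''_V$ for this code.
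Theorem~\ref{thm:pfister} and Fano's inequality give
$H(e'_V\mid e_V,N_V)\le2$.

Given $e'$, the signs $N_z$ are independent, and
$\Pr[N_z=-1\mid e'_z]=\Theta(\Delta)$ for both values of $e_z'$. The relative
entropy between these two conditional laws is thus $O(\Delta)$ in either
direction. It follows that
\[
 I(e'_V;N_V\mid e_V)\le\sum_{z\in V}I(e'_z;N_z\mid e_z)
 \le O(\Delta)\sum_{z\in V}\Pr[e'_z\ne e_z]=O(\Delta v|V|)\;.
\]
Hence $H(c_V\mid e_V)=H(e_V'\mid e_V)=o(v|V|)$. Lemma~\ref{lem:flat} with
$\Lambda=c_V$ now contradicts \eqref{eq:case1}.

\medskip
In the other two cases $q<1/8$, so $v=\Theta(q)$. Let $T$ be as in
Lemma~\ref{lem:rank}, and let $R_V$ be the rate of $\cC_V$. The lemma gives
\begin{align}\label{eq:lowrank}
 \EE\rho(T)\le\big(R+O(1/m)\big)\tau|V|\;.
\end{align}
Theorem~\ref{thm:wei} gives $\rho(T)\ge R_V|T|$. Comparing this with
Lemma~\ref{lem:rank} shows that $\tau=(1+o(1))q$.

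\paragraph{Case 2: $\lambda^3\le q<1/8$.}
Independently of everything else, place each $z\in V$ in $S_0$ with probability
$R_V-\Delta$, in $S_1$ with probability $3\Delta$, and in neither set otherwise.
Let $S:=S_0\cup S_1$. Call $S_0$ \emph{good} if it supports no nonzero word of
$\cC_V^\perp$. This dual code is an RM code of rate $1-R_V$. By
Theorem~\ref{thm:pfister} for the BEC, $S_0$ is good with probability
$1-O(|V|^{-2})$.

Let $\mathcal H$ be the space of words of $\cC_V^\perp$ supported in $S\cap T$,
and let $Q$ be the union of their supports. We have
$\dim\mathcal H\ge|S\cap T|-\rho(T)$, so \eqref{eq:lowrank} gives
$\EE\dim\mathcal H\ge\Delta\tau|V|$. If $S_0$ is good, then a dual word supported
in $S$ is determined by its restriction to $S_1$, and so
$\dim\mathcal H\le|Q\cap S_1|$. The set $Q$ depends only on $(S,T)$, and given
these, each point of $S$ lies in $S_1$ with probability $O(\Delta)$. We conclude
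that $\EE|Q|=\Omega(\tau|V|)$.

Let $b\in\{0,1\}^V$ be a uniform element of $\mathcal H$ if $S_0$ is good, and
let $b:=0$ otherwise. Then $b$ is supported in $T$, and $\EE|b|=\Omega(q|V|)$.
The variable $\Lambda:=(S_0,S_1,b_{S_1})$ determines $b$. Since
$\log(1/\tau)=O(k)$ and $\Delta k\to0$,
\[
 I(\Lambda;e_{V^c}\mid e_V)\le H(b_{S_1}\mid S_0,S_1)
 \le3\Delta|V|\,h(\tau)=o(v|V|)\;.
\]

It remains to show that $b$ predicts $f^2$. The variable
$\pi_z-f_z^2/(1+\sigma^2)$ is nonnegative and has mean $o(q)$. It is at least
$\frac23\pi_z$ when $|f_z|<1/2$. Hence $\Pr[z\in T,\,|f_z|<1/2]=o(q)$, and
\[
 \sum_{z\in V}\Cov(b_z,f_z^2)\ge\Big(\frac14-q\Big)\EE|b|-o(q|V|)=\Omega(q|V|)\;.
\]
As $\sum_z\Var b_z\le\tau|V|$, the Cauchy--Schwarz inequality gives
$\sum_{z\in V}\Var\EE[f_z^2\mid\Lambda,e_V]=\Omega(v|V|)$. This contradicts
Lemma~\ref{lem:flat}.

\paragraph{Case 3: $q<\lambda^3$.}
We first show that $T$ is small for most of its expected size. Apply
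Lemma~\ref{lem:subspace} with $S=\emptyset$, $\eta=n^{-1/20}$ and $\Pi$ the
projection onto the constant vectors. Since $v\ge n^{-1/2}$, the average of
$f_z^2$ over all $z$ has variance $O(n^{-1/21}q)$. By double transitivity, for
$z\ne z'$,
\[
 \EE\pi_z\pi_{z'}\le\sigma^{-4}\,\EE f_z^2f_{z'}^2
 \le K^8\big(q^2+O(n^{-1/21}q)\big)=O(K^8\lambda^3\tau)\;.
\]
Therefore
\[
 \EE\big[|T|\,1_{|T|>\lambda^2|V|}\big]\le\frac{\EE|T|^2}{\lambda^2|V|}
 =O(K^{-4}\tau|V|)\;.
\]
If $|T|\le\lambda^2|V|=2^{m-3k}$, then Theorem~\ref{thm:wei} and
Fact~\ref{fac:rate} give
\[
 \rho(T)\ge R(m-3k,r-k)\,|T|\ge\big(R+\Omega(k/\sqrt m)\big)|T|\;.
\]
So $\EE\rho(T)\ge(R+\Omega(k/\sqrt m))\tau|V|$, which contradicts
\eqref{eq:lowrank}.\qed

\subsection{Proof of Theorem~\ref{thm:threshold}}

By \eqref{eq:sums}, $H(X\mid Y)$ is nondecreasing in $r$ and $n-H(Y)$ is
nonincreasing in $r$. So it suffices to consider the largest $r$ in the first
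statement and the smallest $r$ in the second. In both cases
$R=C+O(1/\sqrt m)$, and $|\theta^*-\theta_0|=\Omega(\delta)\ge3\delta_0$.

Truncate $L$ to the range $[-m,m]$. The result $\tilde L$ is nondecreasing, with
total increase at most $2m$. By the Hardy--Littlewood maximal inequality, every
$\theta$ outside a set of measure $O(m/K)<\delta_0$ satisfies
$|\tilde L(\theta')-\tilde L(\theta)|\le K|\theta'-\theta|$ for all $\theta'$. If
such a $\theta$ has $v\ge n^{-1/2}$, then $|L(\theta)|\le m/2$, and the
truncation has no effect within distance $1/K$ of $\theta$. By
Proposition~\ref{prop:none}, there are therefore
\[
 \theta_1\in[\theta^*+\delta_0,\theta^*+2\delta_0]\;,\qquad
 \theta_2\in[\theta^*-2\delta_0,\theta^*-\delta_0]
\]
at which $v<n^{-1/2}$, that is, $\min(q,1-q)\le2n^{-1/2}$.

At every correlation, the inequality $h((1-x)/2)\le\sqrt{1-x^2}$, the chain rule
and \eqref{eq:extr} give
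\[
 H(X\mid Y)\le n\sqrt{1-q}\;,\qquad n-H(Y)\le nq\;.
\]
At $\theta_1$, \eqref{eq:balance} now implies $q=\Omega(\delta_0)$. Hence
$1-q\le2n^{-1/2}$ and $H(X\mid Y)\le2n^{3/4}$. At $\theta_2$ it implies
$1-q=\Omega(\delta_0^2)$. Hence $q\le2n^{-1/2}$ and $n-H(Y)\le2\sqrt n$. In the
first statement $\theta_1\le\theta_0-\delta_0$, and in the second
$\theta_2\ge\theta_0+\delta_0$. Both statements follow by monotonicity in the
correlation.\qed

\subsection{Proof of Theorem~\ref{thm:main}}

The lower bounds follow from Fact~\ref{fac:lower}. We prove the upper bounds.

\paragraph{Below capacity.}
Let $R(m,r)\le C-\delta$ and $d:=2^{m-r}$. Then $r\le0.51m$ and
$d\ge n^{0.49}$. By \eqref{eq:sums} and Fano's inequality, it is enough to bound
the block error probability by $\beta^{(1-o(1))d}$.

An error requires a nonzero codeword $c$ whose \emph{advantage}
$-\sum_{z\in c}e_z$ is nonnegative. For a given $c$, this has probability at most
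$\beta^{|c|}$. Lemma~\ref{lem:weights} settles the case $r\le0.3m$, and it
handles the light words in general. So assume $d\le n^{0.7}$, and let
$\mathrm{adv}(e)$ be the largest advantage of a heavy word.

Consider the correlation $\theta_0-\delta_0$. The posterior probability of the
transmitted word is at most $2^{-\Omega(\max(\mathrm{adv},0))}$. Hence
$\EE\,\mathrm{adv}=O(H(X\mid Y))=O(n^{3/4})$ by Theorem~\ref{thm:threshold}.
Changing one coordinate changes $\mathrm{adv}$ by at most $2$, so McDiarmid's
inequality gives
\[
 \Pr[\mathrm{adv}\ge n^{0.9}]\le\exp(-\Omega(n^{0.8}))\;.
\]
This noise is obtained from noise with correlation $\theta_0$ by turning each
$+1$ into $-1$ with some probability $s=\Theta(\delta_0)$. Suppose that a heavy
word $c$ has nonnegative advantage before the change. Afterwards its advantage
has mean at least $s|c|\ge n^{0.95-o(1)}$ and variance at most $n$, so it
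exceeds $n^{0.9}$ with probability at least $1/2$. Thus, at correlation
$\theta_0$,
\[
 \Pr[\mathrm{adv}\ge0]\le2\exp(-\Omega(n^{0.8}))\le\beta^d\;.
\]

\paragraph{Above capacity.}
Let $R(m,r)\ge C+\delta$ and $r<m$. The dual code $\cC^\perp=\RM(m,m-r-1)$ has
degree at most $0.51m$ and distance $d:=2^{r+1}\ge n^{0.49}$. By
\eqref{eq:sums}, it is enough to show $n-H(Y)\le\theta_0^{(2-o(1))d}$.

Let $P_\theta$ be the density of $Y$ with respect to the uniform measure at
correlation $\theta$. Its Fourier coefficient at $c$ is $\theta^{|c|}$ if
$c\in\cC^\perp$, and zero otherwise. The relative entropy of a density is at
most twice the sum of the squares of its nontrivial coefficients. So
Lemma~\ref{lem:weights} settles the case $m-r-1\le0.3m$, and we may assume
$d\le n^{0.7}$.

Let $\theta:=\theta_0+\delta_0$. The function $\log P_\theta(Y)=\log P_\theta(e)$
changes by $O(1)$ when one coordinate is flipped. Its mean is at most $2\sqrt n$
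by Theorem~\ref{thm:threshold}. By McDiarmid's inequality, it exceeds $n^{0.9}$
with probability $\eps\le\exp(-\Omega(n^{0.8}))$.

Let $P'$ equal $P_\theta$ where $P_\theta\le2^{n^{0.9}}$, and zero elsewhere. It
is invariant under $\cC$, so its spectrum lies in $\cC^\perp$. Moreover,
$|\widehat{P'}(c)|\le\theta^{|c|}+\eps$ and
$\sum_c\widehat{P'}(c)^2\le2^{n^{0.9}}$. Now apply further noise with
correlation $t:=\theta_0/\theta\le1-\delta_0$. This turns $P_\theta$ into
$P_{\theta_0}$ and multiplies the coefficient at $c$ by $t^{|c|}$. By
Lemma~\ref{lem:weights},
\[
 \sum_{c\ne0}t^{2|c|}\widehat{P'}(c)^2
 \le2\sum_{c\text{ light}}\theta_0^{2|c|}
 +2\eps^2\sum_{c\text{ light}}t^{2|c|}+t^{2n^{0.95}}2^{n^{0.9}}
 \le\theta_0^{(2-o(1))d}\;,
\]
where the sums run over $\cC^\perp$. The discarded part has mass $\eps$. By
convexity, it adds at most $\eps n$ to the relative entropy $n-H(Y)$, which is
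negligible.\qed

\section{Counterexample}\label{sec:counter}

We now prove Theorem~\ref{thm:counter}. It rests on the elementary fact that
$\RM(m,m-3)$ cannot correct four random errors, although its syndrome stays far
from uniform for many more.

Let $m$ be the largest integer with $2^mp\le m/4$. Then $np>m/8$, and
$m\to\infty$ as $p\to0$. Take
\[
 A:=\{3,\ldots,m\}\;,\qquad B:=\{1,\ldots,m-3\}\;.
\]
In the decoding order, $A$ is the last set of size $m-2$ and $B$ is the first set
of size $m-3$. Let $\mathcal X:=\{\mathbf 1+z:E_z=1\}$. For every set $A'$, the
bit $W_{A'}$ is the \emph{moment} $\sum_{x\in\mathcal X}\prod_{i\notin A'}x_i$.
We use \eqref{eq:W} to compute the two entropies.

\paragraph{The entropy $H_A$ tends to $0$.}
The bits $W_{<A}$ include every entry of the matrix
$Q:=\sum_{x\in\mathcal X}xx^T$ other than $Q_{12}=Q_{21}=W_A$. The two candidates
for this matrix are $Q$ and $Q':=Q+b_1b_2^T+b_2b_1^T$, where $b_1,b_2$ are the
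first two standard basis vectors.

Suppose that the span of $\mathcal X$ meets the span of $b_1,b_2$ only in zero.
Then $b_1$ is not in the column space of $Q$. Also, some $y$ orthogonal to
$\mathcal X$ has $y_1=0$ and $y_2=1$, and then $Q'y=b_1$. So the correct
candidate can be recognized. By symmetry, all nonzero vectors are equally likely
to lie in the span of $\mathcal X$. Our supposition therefore fails with
probability at most
\[
 \frac{3\,\EE2^{|\mathcal X|}}{n-1}\le\frac{3e^{m/4}}{2^m-1}\to0\;.
\]
Fano's inequality gives $H_A\to0$.

\paragraph{The entropy $H_B$ tends to $1$.}
The bits $W_{<B}$ are the moments of degree at most two, and $W_B$ is the moment
of $x_{m-2}x_{m-1}x_m$. Draw a sequence of independent uniform points whose
length is Poisson with mean $-\frac n2\ln(1-2p)\ge np$. The set of points
occurring an odd number of times has the law of $\mathcal X$, and its moments
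are sums over the sequence.

Split the sequence into consecutive quadruples. Call a quadruple \emph{good} if
its projection to the last three coordinates is affinely independent, which has
probability $21/64$. A good quadruple exists with probability $1-o(1)$. When one
exists, take the first, and add the sum of its four points to each of them. This
is a measure-preserving involution. It replaces the quadruple by the other four
points of the three-dimensional flat that it spans.

Every monomial of degree at most two sums to zero over that flat, while
$x_{m-2}x_{m-1}x_m$ sums to one. So the involution preserves $W_{<B}$ and flips
$W_B$. On the event that a good quadruple exists, $W_B$ is thus uniform given
$W_{<B}$. Hence $H_B\ge1-o(1)$.\qed

\section{Remaining Proofs}\label{sec:remaining}

\subsection{Proof of Fact~\ref{fac:lower}}

Reveal all information bits other than $U_A$. What remains is a repetition code
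of length $d$. If $d=1$, its conditional entropy is $h(p)$. Otherwise, its
conditional entropy is at least the probability of a tie, which is
$\binom d{d/2}(p(1-p))^{d/2}\ge\beta^d/\sqrt{2d}$.

For the second bound, $W_A$ is a sum of $2^{|A|}$ noise bits. By \eqref{eq:W},
$1-H_A\ge1-H(W_A)=\capa(\theta_0^{2^{|A|}})$, and \eqref{eq:cap} applies.\qed

\subsection{Proof of Lemma~\ref{lem:weights}}

We follow~\cite{KLP12}. Let $s\le n^{0.95}$ and
$\ell:=\lfloor\log(n/s)\rfloor-2\ge0.049m$. Let $c$ be a codeword of weight at
most $s$. For uniform $a_1,\ldots,a_\ell\in\FF_2^m$, consider the derivative
\[
 x\mapsto\sum_{J\subseteq[\ell]}c\Big(x+\sum_{i\in J}a_i\Big)\;.
\]
At each point $x$, it equals $c(x)$ with probability at least
$1-2^\ell s/n\ge3/4$. By Hoeffding's inequality and a union bound over $x$, the
word $c$ is the pointwise majority of some $O(m)$ such derivatives.

A nonzero derivative has independent directions, is invariant under their span,
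and has degree at most $r-\ell$. It is therefore specified by $\ell m$ bits and
a word of $\RM(m-\ell,r-\ell)$. We have $r-\ell\le(m-\ell)/2-0.01m$, so this
code has dimension at most $2^{m-\ell}n^{-\Omega(1)}=sn^{-\Omega(1)}$. The number
of codewords of weight at most $s$ is thus at most
$\exp(O(m^3)+sn^{-\Omega(1)})$. Since $\ln(1/x)\ge\delta_0=n^{-o(1)}$, summing
over $s\ge d$ proves the first claim.

If $r\le0.3m$, the code has at most $2^{n^{0.9}}$ words. The heavy ones then
contribute at most $2^{n^{0.9}}x^{\max(d,n^{0.95})}\le x^{(1-o(1))d}$.\qed

\subsection{Proof of \eqref{eq:influence}}

The case $j=z$ is trivial, so let $j\ne z$. Condition on all outputs other than
$Y_z$ and $Y_j$. Let $a$ and $b$ be the conditional means of $X_z$ and $X_j$, and
let $\kappa$ be their conditional covariance. If coordinate $j$ is sent with
correlation $\theta_j$, then Bayes' rule gives
\[
 F_z(Y)=a+\frac{\theta_jY_j\kappa}{1+\theta_jY_jb}\;,\qquad
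 \EE F_z(Y)^2=\EE\Big[a^2+\frac{\theta_j^2\kappa^2}{1-\theta_j^2b^2}\Big]\;.
\]
The first formula shows that $\EE(f_z-f_z^j)^2=O(\EE\kappa^2)$. The second shows
that $\partial q/\partial\theta_j\ge2\theta\,\EE\kappa^2$. By double transitivity,
$\partial q/\partial\theta_j=q'(\theta)/(n-1)$, and regularity gives
$q'(\theta)\le Kv$.\qed

\end{document}
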